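\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=29mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\bM}{\mathbf M}\newcommand{\bN}{\mathbf N}\newcommand{\bJ}{\mathbf J}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}\DeclareMathOperator{\Div}{div}
\newcommand{\nvol}{\widehat{\vol}}
\begin{document}
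\title[Polynomial bounds for complements]{Polynomial bounds for complements\\ on Fano type varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a log canonical pair of dimension $d$, with $X$ of Fano
type and $-(K_X+B)$ nef. Suppose that the coefficients of $B$ lie in
$\frac1q\Z$, or more generally in the associated hyperstandard set.
We prove that $(X,B)$ has a monotone $n$-complement with
$n\le C_d\,q^{d2^{d+3}}$. Thus the index in Birkar's theorem on
complements is polynomial in the denominator of the coefficients.
The exponent cannot be smaller than $2^d$. The theorem also holds for
generalised pairs whose nef part has Cartier index $q$. It gives
polynomial bounds for the index of log Calabi--Yau pairs of Fano type
and for the log canonical threshold of the maximal ideal on a klt germ
of index $q$. The proof combines a cone construction with a periodic
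Riemann--Roch argument.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\C$, and all boundaries are rational.

A complement turns a log Fano pair into a log Calabi--Yau pair of
controlled index. Birkar \cite{Bir19} proved Shokurov's conjecture that
this index is bounded in terms of the dimension and the coefficient
set. We study how the bound depends on the coefficient set.

For a positive integer $q$ put
\[
 \Phi_q=\Bigl\{1-\frac rm:\ r\in\tfrac1q\Z\cap[0,1],\ m\in\Z_{>0}\Bigr\}.
\]
Every hyperstandard set is contained in some $\Phi_q$, and $\Phi_1$ is
the set of standard coefficients together with $1$. A \emph{$q$-pair}
is a projective generalised log canonical pair $(X,B+\bM)$ such that
$B$ has coefficients in $\Phi_q$ and $q\bM$ is b-Cartier. Ordinary
pairs are the case $\bM=0$. For a multiple $n$ of $q$, an
\emph{$n$-complement} is a divisor $B^+\ge B$ such that $(X,B^++\bM)$
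is generalised log canonical and $n(K_X+B^++M_X)\sim0$. In particular,
all our complements are monotone.

\subsection{Main results}

\begin{theorem}[Polynomial complements]\label{main}
For every $d$ there is a constant $C_d$ with the following property.
If $(X,B+\bM)$ is a $q$-pair of dimension $d$, the variety $X$ is of
Fano type, and $-(K_X+B+M_X)$ is nef, then there is an $n$-complement
with
\[
                        n\le C_d\,q^{\,d2^{d+3}}.
\]
No bound of this form holds with an exponent smaller than $2^d$, even
for $X=\PP^d$ and $\bM=0$.
\end{theorem}

Hence the optimal exponent is $2^{d+O(\log d)}$. We assume no positive
lower bound for log discrepancies, and no bigness of $-(K_X+B+M_X)$.
When this divisor is numerically trivial, $B^+=B$, so we obtain the
following.

\begin{corollary}[Polynomial index bound]\label{index}
If $(X,B+\bM)$ is a $q$-pair of dimension $d$ with $X$ of Fano type and
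$K_X+B+M_X\equiv0$, then $n(K_X+B+M_X)\sim0$ for some positive
$n\le C_dq^{d2^{d+3}}$.
\end{corollary}

\begin{corollary}[Klt singularities]\label{local}
Let $x\in(X,B)$ be a klt germ of dimension $d\ge2$ at a closed point,
with coefficients in $\Phi_q$. Near $x$ there is an $n$-complement
having $x$ as a log canonical centre, with
$n\le C_{d-1}q^{(d-1)2^{d+2}}$. If $q(K_X+B)$ is Cartier, then
\[
       \lct(X,B;\mathfrak m_x)\ge C_{d-1}^{-1}\,q^{-(d-1)2^{d+2}}.
\]
\end{corollary}

Table~\ref{tab} compares these exponents with those forced by the
examples in Section~\ref{examples}. We do not determine the exact
exponents, and the constants $C_d$ are not explicit.

\begin{table}[htbp]\centering\small
\caption{Exponents of $q$ in dimension $d$.}\label{tab}
\begin{tabular}{@{}llll@{}}
\toprule
Invariant & Setting & Sufficient & Necessary\\\midrule
Index of a complement & Fano type & $d2^{d+3}$ & $2^d$\\
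Index of $K_X+B+M_X$ & Fano type, Calabi--Yau & $d2^{d+3}$ & $2^d$\\
$1/\lct(\mathfrak m_x)$ & Klt germ of index $q$ & $(d-1)2^{d+2}$ & $2^{d-1}$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Ideas of the proofs}
The usual proof rounds the coefficients above some $1-\delta$ up to
one, and then takes $n$ divisible by all remaining denominators. A
polynomial bound faces two obstacles. The number $\delta$ comes from
an ascending chain condition, with no stated dependence on $q$.
Moreover, even if $1/\delta$ is polynomial in $q$, the least common
multiple of the integers up to $1/\delta$ is not.

For the first obstacle we use the projective cone over
$q(K_X+B+M_X)$, in a situation where this divisor is ample. On the
cone, the log discrepancies become multiples of $1/q$. If
$K_X+B+M_X$ is very small, we can modify the boundary to obtain a
$(1/q)$-lc Calabi--Yau structure on the cone, together with a very
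singular anticanonical divisor. The interpolation theorem of
Bie--Du--Yu \cite{BDY} then gives $\delta$ of order
$q^{-(2^{d+1}-1)}$.

For the second obstacle we never clear all denominators. On an
exceptional pair, the gap $\delta$ gives a polynomial lower bound for
all local volumes. This bounds each local Cartier index separately,
say by $r$. The Hilbert function of $-(K_X+B+M_X)$ then satisfies a
linear recurrence of order $O(r^2)$, which produces a section in
polynomial degree. On a non-exceptional pair we induct on the
dimension, using a lifting lemma which does not require $nB$ to be
integral.

\subsection{Earlier work and organisation}
Complements were introduced by Shokurov, who bounded them on surfaces
\cite{Sho}. The induction by lifting from a divisor and descending
along a fibration is due to Prokhorov--Shokurov \cite{PS} and Birkar
\cite{Bir19}. The existence of a bound depending on $d$ and $q$ is
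\cite[Theorems 1.7, 1.8 and 1.10]{Bir19}. We use these results only
for $q=1$. To the best of our knowledge, a polynomial dependence on
$q$ has not previously been published in arbitrary dimension.

Our starting point is the work of Bie \cite{Bie} on polynomial bounds
for $\eps$-lc log Calabi--Yau surfaces. In the proof of his cubic
threshold theorem, he annihilates the periodic terms of Riemann--Roch
by a difference operator, so that local periods contribute
additively. Lemma~\ref{periodic} extends that device to every
dimension. The sharp bounds of \cite{BDY} for $\eps$-lc Fano type
varieties, which build on the projection method of Jiao \cite{Jiao},
are our main quantitative input. Both \cite{Bie} and \cite{BDY} take a
discrepancy bound as a hypothesis, whereas here it has to be deduced
from the coefficients. The induction between local and global
thresholds in Section~\ref{gaps} follows Hacon--McKernan--Xu
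\cite{HMX} and Birkar--Zhang \cite{BZ}.

Section~\ref{prelim} lists the results we use. Section~\ref{gaps}
proves the polynomial gaps. Sections~\ref{exceptional} and
\ref{nonexceptional} treat exceptional and non-exceptional pairs.
Section~\ref{examples} contains the examples.

\section{Preliminaries}\label{prelim}

\subsection{Conventions and standard results}
We follow \cite{KM} for pairs, and \cite{BZ} and
\cite[Section 2.13]{Bir19} for generalised pairs. We omit the word
``generalised'' before lc, klt and dlt. The nef part $\bM$ descends to
a nef $\Q$-divisor on some resolution, and $M_X$ is its trace on $X$.
For a divisorial valuation $v$, we write $v(\bM)$ for the coefficient
of $\bM$ and $A(v;\,\cdot\,)$ for the log discrepancy. Both extend
linearly to multiples of $v$, including the trivial valuation. If
$M_X$ is $\Q$-Cartier, then $v(M_X)\ge v(\bM)$ by the negativity
lemma.

A \emph{$\Q$-complement} of $(X,B+\bM)$ is a divisor $B^+\ge B$ with
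$(X,B^++\bM)$ lc and $K_X+B^++M_X\sim_\Q0$. A pair is
\emph{complementary} if it has a $\Q$-complement. It is
\emph{exceptional} if, in addition, all its $\Q$-complements are klt.
We use the following facts from \cite{BCHM} and
\cite[Sections 2.13 and 6.1]{Bir19}. Here $L=-(K_X+B+M_X)$.

\begin{enumerate}[label=(F\arabic*),leftmargin=30pt]
\item A $\Q$-factorial Fano type variety is a Mori dream space. In
particular, let $L$ and $H$ be pseudo-effective. Then one birational
contraction is a minimal model of $L+\eps H$ for all small $\eps>0$.
This contraction is $L$-non-positive, and $L$ is nef on its target.
\item Fano type is preserved by contractions, birational contractions
and small $\Q$-factorialisations. It is also preserved by extracting
divisors of log discrepancy less than one for a $\Q$-complement.
\item Complements push forward under birational contractions. They
pull back crepantly under $L$-non-positive birational contractions.
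\item Let $X$ be $\Q$-factorial and of Fano type. An lc pair with $L$
nef is complementary. If $(X,B+\bM)$ is complementary, then so is
$(X,B'+t\bM)$ for $0\le B'\le B$ and rational $0\le t\le1$. To see
this, run an MMP for $-(K_X+B'+tM_X)$ and use (F3).
\end{enumerate}

\subsection{Quantitative inputs}

\begin{theorem}[{\cite[Theorem 1.3]{BDY}}]\label{BDY}
For every $n$ there is $c_n\in(0,1]$ with the following property. Let
$Y$ be a projective $\Q$-Gorenstein Fano type variety of dimension
$n$. Let $B,D\ge0$ satisfy $B\sim_\Q D\sim_\Q-K_Y$, with $(Y,B)$
$\eps$-lc. Then $(Y,(1-t)B+tD)$ is lc for $0\le t\le c_n\eps^{2^n-1}$.
\end{theorem}

We fix rational numbers $\frac14=\gamma_0\ge\gamma_1\ge\cdots>0$ with
$2\gamma_n<c_{n+1}2^{-(2^{n+1}-1)}$ for $n\ge1$, and set
\[
                 \tau_n(q)=\gamma_n\,q^{-(2^{n+1}-1)}.
\]
This is non-increasing in $n$. The next three results of Birkar are
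used only with parameters depending on the dimension.

\begin{theorem}\label{Birkar}
Fix $d$. There is a positive integer $p$ such that \textup{(i)} and
\textup{(ii)} hold for every projective lc pair $(X,B)$ of dimension
at most $d$, with $X$ of Fano type and coefficients in $\Phi_1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=26pt]
\item \cite[Theorem 1.7]{Bir19} If $-(K_X+B)$ is nef, there is a
$p$-complement.
\item \cite[Proposition 6.3]{Bir19} Let $f:X\to T$ be a contraction
with $\dim T>0$ and $K_X+B\sim_\Q0$ over $T$. Then
$p(K_X+B)\sim pf^*(K_T+B_T+J_T)$, where $B_T$ is the discriminant and
the moduli part $\bJ$ is b-nef with $p\bJ$ b-Cartier.
\item \cite[Theorem 4.2]{Bir23} For each $\sigma>0$ there is
$v(d,\sigma)>0$ as follows. Let $Y$ be a projective $\sigma$-lc
variety of dimension $d$. Let $N\ge0$ be nef and big, with all nonzero
coefficients at least one and $N-K_Y$ pseudo-effective. Then
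$\vol(N)\ge v(d,\sigma)$.
\end{enumerate}
\end{theorem}

The local volume of a $d$-dimensional klt germ is
$\nvol(x,X,\Delta)=\inf_vA(v;X,\Delta)^d\vol(v)$, where $v$ runs over
valuations centred at $x$. It is at most $d^d$ \cite{LX}, and it is
multiplied by the degree under a finite crepant Galois cover of germs
\cite{XZ}.

\subsection{Decompositions and adjunction}
A \emph{$q$-triple} $(\Theta,\Gamma,\bM)$ on $X$ consists of a nef
part with $q\bM$ b-Cartier and two divisors
\[
 \Theta=\sum_P\Bigl(1-\frac1{m_P}\Bigr)P,\qquad
 \Gamma=\sum_P\frac{a_P}{m_P}P,\qquad
 m_P\in\Z_{>0}\cup\{\infty\},\quad a_P\in\tfrac1q\Z_{\ge0},
\]
such that $K_X+\Theta$ and $\Gamma+M_X$ are $\Q$-Cartier. We write
\[
                    X_t=(X,\Theta+t\Gamma+t\bM).
\]
If $X_1$ is lc, it is a $q$-pair. Every $\Q$-factorial $q$-pair arises
in this way. Triples push forward to $\Q$-factorial birational
contractions and restrict to general fibres. On a resolution or a dlt
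modification, we take strict transforms and give each exceptional
divisor $m=\infty$.

\begin{lemma}\label{adjunction}
Let $X$ be $\Q$-factorial with a $q$-triple, and let $X_t$ be lc for
some $t>0$. Let $S$ be a component of $\lfloor\Theta\rfloor$ with
$(X,S)$ plt. There is a $q$-triple on $S$ such that, for every $s$,
the pair $S_s$ is obtained from $X_s$ by adjunction.
\end{lemma}
\begin{proof}
Restrict $\bM$ to $S$ on a resolution. Let $V\subset S$ be a prime
divisor. At the generic point of $V$, the variety $X$ has a cyclic
quotient singularity of some order $l$, and $l$ times every Weil
divisor is Cartier. The coefficient of $V$ in the different of $X_s$
is $\theta+s\gamma$, where
\[
 \theta=1-\frac1l+\frac1l\sum_{P\ne S}k_P\Bigl(1-\frac1{m_P}\Bigr),\qquad
 \gamma=\frac1l\Bigl(\mu+\sum_{P\ne S}\frac{k_Pa_P}{m_P}\Bigr).
\]
Here $k_P\in\Z_{\ge0}$, and $\mu\in\frac1q\Z_{\ge0}$ is the
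contribution of $\bM$; see \cite[Section 4]{BZ}. If $\theta\ge1$, log
canonicity gives $\theta=1$ and $\gamma=0$, and we take $m_V=\infty$.
Otherwise $\sum_{m_P\ge2}k_P\le1$. Then $\theta=1-1/(lm)$ for an
integer $m\ge1$, and $m_P\in\{1,m\}$ whenever $k_P>0$. Thus
$lm\gamma\in\frac1q\Z$, and we take $m_V=lm$.
\end{proof}

\section{Polynomial gaps}\label{gaps}
In this section $q$ is fixed and $\tau_n=\tau_n(q)$.

\subsection{The cone construction}

\begin{proposition}\label{cone}
Let $F$ be projective of dimension $n\ge1$, with a $q$-triple in which
every $m_P$ is finite. Put $G=\Gamma+M_F$, and let $0<\tau\le\frac12$
be rational. Suppose that $F_{1-\tau}$ is $\tau$-lc, that
$K_F+\Theta+G$ is ample, and that
\[
     -(K_F+\Theta+(1-\tau)G)\sim_\Q\kappa(K_F+\Theta+G)
\]
for a rational $\kappa>0$. Then $\tau>2\tau_n$.
\end{proposition}
\begin{proof}
Write $K_F=\Div\omega$ for a rational form $\omega$, and put
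$L=q(K_F+\Theta+G)$. The denominator $l_P$ of the coefficient of $P$
in $L$ divides $m_P$. By hypothesis $G\sim_\Q\mu L$, where
$\mu=(1+\kappa)/(q\tau)$. Consider the projective cone
\[
 Y=\operatorname{Proj}R[z],\qquad
 R=\bigoplus_{j\ge0}H^0(F,\lfloor jL\rfloor)\,y^j,
\]
with function field $\C(F)(y)$. Its divisor at infinity $S$ is ample.
For a divisorial valuation $v$ of $\C(F)(y)$ with value group $\Z$,
let $w$ be its restriction to $\C(F)$. Then $w$ is trivial or a
positive integral multiple of a divisorial valuation. Put
\[
         \lambda=v(y)-w(L),\qquad \lambda^\pm=\max\{\pm\lambda,0\}.
\]
For divisible $j$, the minimum of $v$ on $R_j$ is $j\lambda$. Hence
$v(S)=\lambda^-$. The prime divisors on $Y$ are the following
\cite{Dem}.
\begin{itemize}[leftmargin=20pt]
\item The divisor $S$, for which $w$ is trivial and $v(y)=-1$.
\item Divisors for which $w$ is trivial and $v(y)=0$.
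\item The cone $P_Y$ over a prime divisor $P\subset F$. This valuation
is monomial in $y$ and a local equation of $P$, with $w=l_P\ord_P$ and
$\lambda=0$.
\end{itemize}
Let $G_Y=\sum_Pl_P(\operatorname{coeff}_PG)P_Y$. If
$kG=k\mu L+\Div f$ with $k$ divisible, then
$\Div(fy^{k\mu})=k(G_Y-\mu S)$. Therefore
\begin{equation}\label{GY}
             G_Y\sim_\Q\mu S,\qquad v(G_Y)=w(G)+\mu\lambda^+.
\end{equation}

Put $\Omega=\omega\wedge dy/y$ and $K_Y=\Div\Omega$. Write
$A_\Omega(v)=1+\ord_v\Omega$, and define $A_\omega$ in the same way,
extended linearly to $w$. Since a smooth divisor and $\{y=0,\infty\}$
form an lc pair, the number $\eta=A_\Omega(v)-A_\omega(w)$ is
nonnegative. It is zero for $v=P_Y$. Define
\[
 a(v)=A_\Omega(v)+w(\bM)-\frac{v(y)}q,\qquad
 g(v)=v(G_Y)-\frac{v(S)}{q\tau}-w(\bM).
\]
Then $a(v)\in\frac1q\Z$ and $a(v)=\eta+A(w;F_1)-\lambda/q$. Together
with \eqref{GY}, this gives
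\begin{equation}\label{key}
       a(v)+\tau g(v)=\eta+A(w;F_{1-\tau})+\kappa\lambda^+/q.
\end{equation}
We claim that
\begin{equation}\label{claim}
             A'(v):=a(v)+\max\{g(v),0\}\ge1/q\qquad\text{for all }v.
\end{equation}
This is clear if $a(v)>0$, so assume $a(v)\le0$. If $w$ is nontrivial,
\eqref{key} gives $g(v)\ge1-a(v)/\tau$, and hence $A'(v)\ge1$. If $w$
is trivial, then $v(y)=1$. In that case $a(v)=-1/q$ and
$g(v)=\mu\ge2/q$. This proves the claim.

We now realise $A'$ as a log discrepancy function. Define a b-divisor
$\bN$ by
\[
        v(\bN)=\max\{w(\bM),\ v(G_Y-S/(q\tau))\}.
\]
Both entries are b-nef, because
$G_Y-S/(q\tau)\sim_\Q\kappa S/(q\tau)$. The maximum of two nef Cartier
divisors $N_1,N_2$ is b-nef. Indeed, on a model principalising
$\OO(N_1)+\OO(N_2)$, it defines an invertible quotient of the pullback
of $\OO(N_1)\oplus\OO(N_2)$. Thus $\bN$ is b-nef and big. Its trace on
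$Y$ is $G_Y$.

We have $A'(P_Y)=l_P/m_P\le1$ and $A'(S)=1/q$, while $A'=1$ on the
other prime divisors of $Y$. So $B'=\sum_E(1-A'(E))E$ is effective.
By construction
\[
                  K_Y+B'+G_Y=\tfrac1q\Div y,
\]
and the log discrepancy function of $(Y,B'+\bN)$ is $A'$. In
particular $(Y,B')$ is a klt log Fano pair. Since $\bN$ is nef and big
on a resolution, Kodaira's lemma and \eqref{claim} give $B''\ge B'$
such that $K_Y+B''\sim_\Q0$ and $(Y,B'')$ is $(1/2q)$-lc.

Apply Theorem~\ref{BDY} on a small $\Q$-factorialisation of $Y$ to
$B''$ and $D=B'+\mu S$, with $t=c_{n+1}(2q)^{-(2^{n+1}-1)}>2\tau_n$.
The coefficient of $S$ in $(1-t)B''+tD$ is at least $1-1/q+t\mu$, and
it is at most one. Hence $t\le1/(q\mu)<\tau$.
\end{proof}

\begin{proposition}\label{psef}
Let $X$ be projective of dimension at most $d$, with a $q$-triple. If
$X_1$ is lc and $K_X+\Theta+\Gamma+M_X$ is big, then
$K_X+\Theta+(1-2\tau_d)(\Gamma+M_X)$ is pseudo-effective.
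\end{proposition}
\begin{proof}
Put $\tau=2\tau_d$. We may pass to a log resolution on which $\bM$
descends. Whenever the coefficient of $P$ in $\Theta+(1-\tau)\Gamma$
exceeds $1-\tau$, replace $(m_P,a_P)$ by $(1,1)$. This decreases
$\Theta+(1-\tau)\Gamma$ and does not decrease $\Theta+\Gamma$. We may
therefore assume that $X_{1-\tau}$ is $\tau$-lc and that all $m_P$ are
finite.

If the assertion fails, an MMP for $X_{1-\tau}$ ends with a Mori fibre
space \cite[Lemma 4.4]{BZ}. On this model $X_{1-\tau}$ is still
$\tau$-lc. The divisor $K_X+\Theta+\Gamma+M_X$ is still big, hence
relatively ample. A general fibre is of Fano type and satisfies the
hypotheses of Proposition~\ref{cone}. This gives $\tau>2\tau_d$, a
contradiction.
\end{proof}

\subsection{Local and global thresholds}

\begin{theorem}\label{acc}
Let $X$ be projective of dimension at most $d$, with a $q$-triple, and
let $t<1$ be rational with $X_t$ lc.
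\begin{enumerate}[label=\textup{(\roman*)},leftmargin=26pt]
\item If $t\ge1-\tau_{d-1}$, then $X_1$ is lc.
\item If $t\ge1-\tau_d$ and $K_X+\Theta+t(\Gamma+M_X)\equiv0$, then
$\Gamma+M_X\equiv0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We assume (ii) in dimension less than $d$; it is trivial in dimension
zero.

(i) For finite $m_P$ we have $(1-\frac1{4q})a_P\le1$, so $a_P\le1$.
Suppose $X_1$ is not lc, and increase $t$ to the lc threshold. Some lc
place $v$ of $X_t$ then satisfies $v(\Gamma+M_X)>v(\bM)$. Take a
$\Q$-factorial dlt modification $f:X'\to X$ of $X_t$ and write
\[
               f^*(\Gamma+M_X)=\Gamma'+M_{X'}+N,
\]
with $N\ge0$ exceptional. The centre of $v$ on $X'$ is a stratum of
$\lfloor\Theta'\rfloor$. Near its generic point, $\Gamma'=0$ and $\bM$
descends. Hence $v(N)>0$, and so $N\ne0$.

By the negativity lemma \cite[Lemma 3.6.2]{BCHM}, some component $S$
of $N$ is covered by contracted curves $C$ with $N\cdot C<0$, that is,
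$(\Gamma'+M_{X'})\cdot C>0$. Apply Lemma~\ref{adjunction} to $S$, and
restrict to a general fibre $F$ of the Stein factorisation of $f|_S$.
Then $F_t$ is lc with numerically trivial log canonical divisor, and
$\Gamma_F+M_F\not\equiv0$. This contradicts (ii) for $F$.

(ii) We may assume that $X_t$ is $\Q$-factorial and dlt. The divisor
$G=\Gamma+M_X$ is pseudo-effective. If $G\not\equiv0$, then
$K_X+\Theta\equiv-tG$ is not pseudo-effective. A $(K_X+\Theta)$-MMP is
crepant for $X_t$ and ends with a Mori fibre space. Replacing $X$ by a
general fibre, we may assume that $G$ is ample. By (i), $X_1$ is lc,
and $K_X+\Theta+G\equiv(1-t)G$ is big. By Proposition~\ref{psef},
$(1-2\tau_d-t)G$ is pseudo-effective. This is impossible, since
$t\ge1-\tau_d$.
\end{proof}

\begin{corollary}\label{round}
Let $X$ be $\Q$-factorial and of Fano type, of dimension at most $d$,
with a $q$-triple. If $X_{1-\tau_d}$ is complementary, then so is
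$X_1$.
\end{corollary}
\begin{proof}
Run an MMP for $-(K_X+\Theta+\Gamma+M_X)$. On every model
$X_{1-\tau_d}$ is complementary, hence lc. By Theorem~\ref{acc}(i),
$X_1$ is lc on every model. If the MMP ends with a nef divisor, use
(F4) and (F3). Otherwise it ends with a Mori fibre space, and
$K+\Theta+\Gamma+M$ is ample on a general fibre. On that fibre
$-(K+\Theta+(1-\tau_d)(\Gamma+M))$ is nef. So $\Gamma+M$ is ample
there, and $K+\Theta+t(\Gamma+M)\equiv0$ for some
$t\in[1-\tau_d,1)$. This contradicts Theorem~\ref{acc}(ii).
\end{proof}

\section{Exceptional pairs}\label{exceptional}

From now on fix $d$, and put $\sigma=\tau_d(1)$ and
$m_0=\lceil1/\sigma\rceil$. The letters $c,C$ denote positive
constants depending only on $d$.

Let $(X,B+\bM)$ be a $\Q$-factorial $q$-pair. Write each coefficient
of $B$ that is less than one as $1-r_P/m_P$, with
$r_P\in\frac1q\Z\cap(0,1]$. We separate the large denominators from
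the small ones by setting
\begin{equation}\label{split}
 q'=m_0!\,q,\qquad E=\lfloor B\rfloor,\qquad
 \Theta=\sum_{m_P>m_0}\Bigl(1-\frac1{m_P}\Bigr)P,\qquad
 \Gamma=B-E-\Theta.
\end{equation}
Then $(\Theta+E,\Gamma,\bM)$ is a $q'$-triple, and
\begin{equation}\label{frac}
          \lceil nB\rceil-nB\le\Theta\qquad\text{whenever }q'\mid n.
\end{equation}

\begin{lemma}\label{room}
If $X$ is of Fano type and of dimension at most $d$, and $(X,B+\bM)$
is complementary, there is $\Delta\ge\Theta$ with $(X,\Delta)$ klt and
$-(K_X+\Delta)$ ample.
\end{lemma}
\begin{proof}
Since $(1-\sigma)\lceil\Theta\rceil\le B$, the pair
$(X,(1-\sigma)\lceil\Theta\rceil)$ is complementary by (F4). Apply
Corollary~\ref{round} to the $1$-triple $(0,\lceil\Theta\rceil,0)$.
This gives a $\Q$-complement $\Xi$ of $(X,\lceil\Theta\rceil)$. Take
$\Delta=(1-\eta)\Xi+\eta\Delta_0$, where $\Delta_0$ is a klt log Fano
boundary and $\eta>0$ is small.
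\end{proof}

\subsection{Periodic Riemann--Roch}
The \emph{local index} of a $\Q$-Cartier $\Q$-divisor $D$ at a point
is the least positive integer $e$ such that $eD$ is an integral
Cartier divisor near that point.

\begin{lemma}\label{periodic}
Let $X$ be normal and projective of dimension $d$, with
$\chi(\OO_X)\ne0$. Let $D$ be a $\Q$-Cartier $\Q$-divisor whose local
indices are all at most $r$. Then
$\chi(\OO_X(\lfloor jD\rfloor))\ne0$ for some $1\le j\le(d+1)r^2$.
\end{lemma}
\begin{proof}
Let $\mathcal A=\bigoplus_{j\in\Z}\OO_X(\lfloor jD\rfloor)$. Locally
on $X$ this algebra has a unit $u$ of some degree $e\in[1,r]$, and it
is finite over $\OO_X[u^{\pm1}]$. For a finitely generated graded
$\mathcal A$-module $\mathcal F$, put
$\chi_{\mathcal F}(j)=\chi(X,\mathcal F_j)$. Let $V_k$ be the group
generated by those functions $\chi_{\mathcal F}$ for which the support
of $\mathcal F$ in $X$ has dimension at most $k$. Put $V_{-1}=0$. The
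shift $\mathsf T$, defined by $(\mathsf Th)(j)=h(j+1)$, preserves each
$V_k$.

Modulo $V_{k-1}$, the group $V_k$ is generated by modules $\mathcal F$
with irreducible support. Near the generic point of this support,
multiplication by $u$ is an isomorphism
$\mathcal F\to\mathcal F(e)$. Extend its graph to a graded submodule
of $\mathcal F\oplus\mathcal F(e)$. The kernels and cokernels of the
two projections have smaller support. Therefore
$(\mathsf T^e-1)\chi_{\mathcal F}\in V_{k-1}$.

Let $Q(z)=\prod_{e=1}^r(z^e-1)$. We have shown that
$Q(\mathsf T)^{d+1}\chi_{\mathcal A}=0$. This recurrence has order at
most $(d+1)r^2$ and constant term $\pm1$. Since
$\chi_{\mathcal A}(0)\ne0$, evaluation at $j=0$ proves the lemma.
\end{proof}

\subsection{Local indices and non-vanishing}

\begin{proposition}\label{exc}
An exceptional $q$-pair of dimension $d$, with $X$ $\Q$-factorial and
of Fano type, has an $n$-complement with $n\le Cq^{d2^{d+3}}$.
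\end{proposition}
\begin{proof}
By (F3) we may assume that $L=-(K_X+B+M_X)$ is nef. In \eqref{split}
we have $E=0$. We use the $q'$-triple $(\Theta,\Gamma,\bM)$, and put
\[
               \tau=\tau_d(q'),\qquad H=-(K_X+\Theta).
\]
The divisor $H$ is big by Lemma~\ref{room}. The pair $X_{1-\tau}$ is
complementary by (F4).

\emph{Step 1: every $\Q$-complement of $X_{1-\tau}$ is $\tau$-lc.}
Suppose that a divisor $P$ has log discrepancy less than $\tau$ for
such a complement. Extract $P$ if it is exceptional, obtaining a
$\Q$-factorial Fano type model $Y$. Take strict transforms, but give
$P$ the data $(m_P,a_P)=(1,1)$. Then $Y_{1-\tau}$ is complementary. By
Corollary~\ref{round}, so is $Y_1$, in which $P$ has coefficient one.
Pushing forward gives a non-klt $\Q$-complement of $X_1$, a
contradiction.

We record a consequence. On an exceptional pair, any effective divisor
whose addition makes the log canonical divisor $\Q$-linearly trivial
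yields a klt pair. Otherwise a convex combination with a
$\Q$-complement would be lc but not klt. This applies to $X_1$ and, by
Step 1, to $X_{1-\tau}$. The anti-log canonical divisor of
$X_{1-\tau}$ is $(1-\tau)L+\tau H$, and $L$ is semiample. Therefore
\begin{equation}\label{alpha}
        (X,\Theta+\tau D)\text{ is klt for all }0\le D\sim_\Q H.
\end{equation}

\emph{Step 2: $\vol(H)\ge c\tau^d$.}
Let $X'$ be a minimal model of $H$, with transforms $\Theta'$ and
$H'$. Pushing forward a $\Q$-complement of $X_{1-\tau}$ shows that
$(X',\Theta')$ is $\tau$-lc. Let $f:Y\to X'$ be a $\Q$-factorial model
extracting exactly the exceptional divisors with log discrepancy at
most $\sigma$. Write $K_Y+\Theta_Y=f^*(K_{X'}+\Theta')$. Then $Y$ is
$\sigma$-lc and of Fano type, and the nonzero coefficients of
$\Theta_Y$ lie in $[1-\sigma,1-\tau]$.

By Corollary~\ref{round} with $q=1$, the pair
$(Y,\lceil\Theta_Y\rceil)$ is complementary. By
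Theorem~\ref{Birkar}(i) and (F3), it has a $p$-complement $\Lambda$.
The effective divisor $\Lambda-\Theta_Y\sim_\Q f^*H'$ is nef and big,
and its nonzero coefficients are at least $\tau/p$. Also $-K_Y$ is
pseudo-effective. Theorem~\ref{Birkar}(iii), applied to
$(p/\tau)(\Lambda-\Theta_Y)$, proves Step 2.

\emph{Step 3: the local indices of $q'L$ are at most $C\tau^{-2d}$.}
Let $v$ be a valuation centred at a closed point $x\in X$. If
$s^d\vol(v)<\vol(H)$, a count of sections gives $0\le D\sim_\Q H$ with
$v(D)\ge s$. Then \eqref{alpha} gives $A(v;X,\Theta)\ge\tau s$. Hence
\[
            \nvol(x,X,\Theta)\ge\tau^d\vol(H)\ge c\tau^{2d}.
\]
Let $e$ be the local index of $q'L$ at $x$, and take the associated
cyclic cover of the germ, of degree $e$. In codimension one it is
ramified only over components $P$ of $\Theta$, with index dividing
$m_P$. Thus the crepant pullback of $\Theta$ is effective, and
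$e\cdot\nvol(x,X,\Theta)\le d^d$. This proves Step 3.

\emph{Step 4: non-vanishing.}
Let $\Delta$ be as in Lemma~\ref{room}. For $n=jq'\ge0$ put
$F_n=\lceil nB\rceil-nB$. Then
\[
       \lfloor nL\rfloor=K_X+(\Delta-F_n)+nL-(K_X+\Delta).
\]
By \eqref{frac}, the pair $(X,\Delta-F_n)$ is klt with effective
boundary. Kawamata--Viehweg vanishing gives
$\chi(\lfloor nL\rfloor)=h^0(\lfloor nL\rfloor)$; in particular
$\chi(\OO_X)=1$. Lemma~\ref{periodic}, applied to $q'L$, gives a
member $R\in|\lfloor nL\rfloor|$ for a positive multiple $n$ of $q'$
with
\[
              n\le Cq'\tau^{-4d}\le Cq^{1+4d(2^{d+1}-1)}
               \le Cq^{d2^{d+3}}.
\]
Put $B^+=(\lceil nB\rceil+R)/n$. Then $B^+\ge B$ and
$n(K_X+B^++M_X)\sim0$. The pair $(X,B^++\bM)$ is klt by the
observation following Step 1.
\end{proof}

\section{Non-exceptional pairs}\label{nonexceptional}

\subsection{Lifting without clearing denominators}
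The next lemma is a variant of \cite[Proposition 6.7]{Bir19}. We use
it when $Z$ is a point, and when $Z$ is an affine germ and $\bM=0$.

\begin{lemma}\label{lift}
Let $Y\to Z$ be a contraction, with $Y$ $\Q$-factorial and $Z$ affine.
Let $(Y,B+\bM)$ be lc, with coefficients in $\Phi_q$ and $q\bM$
b-Cartier. Let $S$ be a component of $\lfloor B\rfloor$ mapping to a
point $z\in Z$, and let $q\mid n$. Put $L=-(K_Y+B+M_Y)$. Suppose that
there is a plt pair $(Y,\Delta)$ such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=26pt]
\item $\lfloor\Delta\rfloor=S$ and $\Delta\ge\lceil nB\rceil-nB$;
\item over $Z$, the divisor $L$ is nef and $L-(K_Y+\Delta)$ is nef and
big.
\end{enumerate}
If the $q$-pair $(S,B_S+\bM|_S)$ given by adjunction has an
$n$-complement, then so does $(Y,B+\bM)$ over a neighbourhood of $z$.
\end{lemma}
\begin{proof}
Choose $K_Y$ so that $S$ is not a component of $L$. Put
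$F_n=\lceil nB\rceil-nB$ and $D=\lfloor nL\rfloor=nL-F_n$. Since
\[
            D-S=K_Y+(\Delta-S-F_n)+nL-(K_Y+\Delta),
\]
Kawamata--Viehweg vanishing gives $H^1(Y,D-S)=0$.

The sheaves $\OO_Y(D)$ and $\OO_Y(D-S)$ are Cohen--Macaulay
\cite[Corollary 5.25]{KM}. Their quotient is therefore a reflexive
sheaf of rank one on the normal variety $S$. Computing on the cyclic
quotient charts at the codimension one points of $S$ identifies it
with $\OO_S(\lfloor D|_S\rfloor)$. At such a point, of order $l$, the
coefficient of $D|_S$ lies in $\frac1l\Z$. The coefficient of $F_n|_S$
is less than $1/l$, because $(Y,S+F_n)$ is plt. Hence
$\lfloor D|_S\rfloor=\lfloor nL|_S\rfloor$.

It follows that the section defining an $n$-complement $B_S^+$ lifts
to $Y$. We obtain $B^+\ge B$ with $n(K_Y+B^++M_Y)\sim0$ and
$(B^+-B)|_S=B_S^+-B_S$.

It remains to show that $(Y,B^++\bM)$ is lc near the fibre over $z$.
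For small $\eta>0$ consider the pair
\[
      \bigl(Y,(1-2\eta)B^++\eta B+\eta\Delta+(1-\eta)\bM\bigr).
\]
Its adjunction to $S$ is klt, so it is plt near $S$ by inversion of
adjunction. Its anti-log canonical divisor is $\Q$-linearly equivalent
to $\eta(L-K_Y-\Delta)$, which is nef and big over $Z$. By the
connectedness principle \cite[Lemma 2.14]{Bir19}, the pair is plt near
the whole fibre. Letting $\eta\to0$ finishes the proof.
\end{proof}

\subsection{Reduction to lower dimension}
In this subsection $(X,B+\bM)$ is a $q$-pair of dimension $d$, with
$X$ $\Q$-factorial and of Fano type. We assume that it has a
$\Q$-complement $B^*$ and that $E=\lfloor B\rfloor\ne0$. With the
notation \eqref{split}, put
\[
     L=-(K_X+B+M_X),\qquad D=-(K_X+\Theta+E)=L+\Gamma+M_X.
\]

\begin{proposition}\label{big}
Suppose that $D$ is big. There is a $q'$-pair of dimension $d-1$,
satisfying the hypotheses of Theorem~\ref{main}, each of whose
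$n$-complements with $q'\mid n$ gives an $n$-complement of
$(X,B+\bM)$.
\end{proposition}
\begin{proof}
We first construct an ordinary Calabi--Yau boundary with a single lc
place. Lemma~\ref{room} gives a klt $\Q$-complement $\Xi_0$ of
$(X,\Theta)$. Write $D\sim_\Q2A+G+sE$, with $A\ge0$ general and ample,
$G\ge0$ and $s>0$. Take a log resolution $\pi:W\to X$ of all these
data on which $\bM$ descends. Write
$\pi^*A\sim_\Q A_W+\sum c_iF_i$, with $A_W$ ample and $c_i>0$. We may
arrange that the $F_i$ include all divisors on $W$ which are lc places
of $(X,B^*+\bM)$, and that the $c_i$ are general. Let $\Xi_1$ be the
generalised Calabi--Yau structure with nef part $A_W$ and boundary
\[
              \Theta+(1+s)E+G+A+\pi_*\textstyle\sum c_iF_i.
\]

The components of $E$ have negative log discrepancy for $\Xi_1$.
Consider the log discrepancies for $(1-u)\Xi_0+u\Xi_1$ of those $F_i$
which are lc places of $(X,B^*+\bM)$. As the $c_i$ are general, there
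is a rational $u\in(0,1)$ for which exactly one of them vanishes and
the others are positive. Call that divisor $S$. For small $\eta>0$,
the combination
\[
           (1-\eta)(B^*+\bM)+\eta\bigl((1-u)\Xi_0+u\Xi_1\bigr)
\]
is lc with unique lc place $S$. Its nef part is ample on $W$, so we
may replace it by a general effective divisor. The result is an
ordinary lc pair $(X,\Delta^*)$ with unique lc place $S$, such that
$K_X+\Delta^*\sim_\Q0$ and $\Delta^*\ge\Theta+\eta uA$.

If $S$ is a divisor on $X$, let $Y=X$. Otherwise let $Y\to X$ be the
$\Q$-factorial extraction of $S$. In the second case the strict
transform of $\Delta^*-\Theta$ is ample over $X$, because $(X,\Theta)$
is klt. Let $\Delta_Y^*$ be the crepant transform of $\Delta^*$, and
let $\Theta_Y$ be the strict transform of $\Theta$ with $S$ removed.
In both cases there is an ample divisor $H$ with
\[
                   0\le H\le\Delta^*_Y-\Theta_Y-S.
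\]
Let $B_Y$ be the strict transform of $B$, with the coefficient of $S$
set equal to one. It is at most the crepant transform of $B^*$. So
$L_Y=-(K_Y+B_Y+M_Y)$ has an effective representative not containing
$S$.

Let $Y'$ be a minimal model of $L_Y+\eps H$ as in (F1). The divisor
$S$ is not contained in the augmented base locus of $L_Y+\eps H$. It
is therefore not contracted, and $L_{Y'}+\eps H_{Y'}$ is nef and big
both on $Y'$ and on $S$. The two Calabi--Yau structures are preserved
crepantly. Hence $(Y',B_{Y'}+\bM)$ is lc, and
$\Delta=\Delta^*_{Y'}-\eps H_{Y'}$ is a plt boundary with
$\lfloor\Delta\rfloor=S$ and $\Delta\ge\Theta_{Y'}$.

Adjunction of $\frac12(B_{Y'}+\bM+\Delta)$ to $S$ gives a klt pair
whose anti-log canonical divisor is nef and big. Thus $S$ is of Fano
type. By Lemma~\ref{adjunction}, adjunction of $B_{Y'}+\bM$ gives a
$q'$-pair on $S$ with nef anti-log canonical divisor. By \eqref{frac}
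and Lemma~\ref{lift}, its $n$-complements lift to $Y'$. They give
$n$-complements of $(X,B+\bM)$ by (F3).
\end{proof}

\begin{proposition}\label{nonbig}
Suppose that $D$ is not big. There is a $pq'$-pair of dimension less
than $d$, satisfying the hypotheses of Theorem~\ref{main}, each of
whose $n$-complements with $pq'\mid n$ gives an $n$-complement of
$(X,B+\bM)$.
\end{proposition}
\begin{proof}
By (F1) and (F3), we may assume that $L+\eps D$ is nef for
$0\le\eps\le\eps_0$. For $0<\eps<\eps_0$ this divisor defines a
contraction $f:X\to T$, over which both $L$ and $D$ are $\Q$-linearly
trivial. Since $D-L$ is pseudo-effective, $L+\eps D$ is not big. So
$\dim T<d$, and $T$ is of Fano type by (F2).

On a general fibre, $\Gamma+M_X=D-L$ is numerically trivial. Hence
$\Gamma$ is vertical. By the negativity lemma, $\bM$ is numerically
trivial on a resolution of a general fibre. We claim that, after
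changing $q\bM$ by a principal divisor, $\bM$ is the pullback of a nef
part $\bM'$ on $T$ with $q\bM'$ b-Cartier.

Indeed, the general fibres are rationally connected \cite{Zha}, so
$q\bM$ is linearly trivial on the generic fibre. We may thus assume
that $\bM$ is vertical. Take an equidimensional birational model of
$f$ over a smooth base, on which $\bM$ descends. On this model a
vertical nef divisor is the pullback of a nef $\Q$-divisor, by
Zariski's lemma. On a resolution, the fibre over each prime divisor of
the base has a component of multiplicity one \cite{GHS}. This makes
$q\bM'$ integral on the smooth base and proves the claim.

If $T$ is a point, then $\Gamma=0$ and $q\bM\sim0$.
Theorem~\ref{Birkar}(i) shows that $B$ is a $pq'$-complement. Assume
$\dim T>0$. Theorem~\ref{Birkar}(ii) gives
\begin{equation}\label{cbf}
           p(K_X+\Theta+E)\sim pf^*(K_T+B_T^0+J_T).
\end{equation}
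Write $\Gamma+M_X=f^*(\Gamma_T+M'_T)$. Over the generic point of each
prime divisor of $T$ we have $\Gamma=f^*\Gamma_T$, so $\Gamma_T\ge0$.
With $B_T=B_T^0+\Gamma_T$, we obtain
\begin{equation}\label{cbf2}
           p(K_X+B+M_X)\sim pf^*(K_T+B_T+J_T+M'_T).
\end{equation}

Let $R\ge0$ be $\Q$-Cartier on $T$, and let $v$ be a divisorial
valuation on $X$ with restriction $w$ to $T$. Passing from
$(X,\Theta+E)$ to $(X,B+f^*R+\bM)$ lowers the log discrepancy of $v$
by $w(\Gamma_T+M'_T+R)-w(\bM')$. Passing from $(T,B_T^0+\bJ)$ to
$(T,B_T+R+\bJ+\bM')$ lowers that of $w$ by the same amount. By the
definition of the discriminant b-divisor,
\begin{equation}\label{inv}
 (X,B+f^*R+\bM)\text{ is lc}\iff(T,B_T+R+\bJ+\bM')\text{ is lc}.
\end{equation}
In particular $(T,B_T+\bJ+\bM')$ is lc.

We check its coefficients. Let $P\subset T$ be a prime divisor, with
coefficient $1-\psi$ in $B_T^0$ and $\gamma$ in $\Gamma_T$. Choose a
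component $Q$ of the fibre over the generic point of $P$, of
multiplicity $l$. If $Q\subset E$, then $\psi=\gamma=0$. Otherwise $Q$
has coefficient $1-1/m$ in $\Theta$, for some $m\ge1$, and
$0\le\psi-\gamma\le1/(lm)$. Comparing the coefficients of $Q$ in
\eqref{cbf} gives $plm\psi\in\Z$. The coefficient of $Q$ in $\Gamma$
is $l\gamma$, so $q'lm\gamma\in\Z$. Thus
$1-\psi+\gamma\in\Phi_{pq'}$.

So $(T,B_T+\bJ+\bM')$ is a $pq'$-pair with nef anti-log canonical
divisor. If $B_T+R$ is an $n$-complement, then so is $B+f^*R$, by
\eqref{cbf2} and \eqref{inv}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $d$. For a point we take $n=q$. We may assume that
$X$ is $\Q$-factorial. The pair is complementary by (F4). If it is
exceptional, apply Proposition~\ref{exc}.

Otherwise take a non-klt $\Q$-complement $B^*$ and a $\Q$-factorial
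dlt modification of $(X,B^*+\bM)$. This model is of Fano type by (F2).
Replace $B$ by its strict transform, with coefficient one on every
reduced component of the crepant transform of $B^*$. By (F3), it
suffices to treat the new pair, for which $\lfloor B\rfloor\ne0$.
Propositions~\ref{big} and \ref{nonbig} reduce the problem to a pair
of smaller dimension, with $q$ replaced by $q'$ or $pq'$. Since
$pq'\le Cq$, the induction hypothesis gives the stated bound. The
lower bound for the exponent is Example~\ref{ex-global}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
By \cite[Lemma 1]{Xu}, there is a plt blow-up of $(X,B)$ whose
exceptional divisor $S$ has centre $x$. Let $Y$ be a small
$\Q$-factorialisation of it, and let $\Delta$ be the sum of $S$ and
the strict transform of $B$. Then $(Y,\Delta)$ is plt. The divisor
$-(K_Y+\Delta)$ is nef and big over $X$, and also on $S$. By
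Lemma~\ref{adjunction} and Theorem~\ref{main}, the induced klt pair on
$S$ has an $n$-complement with $n\le C_{d-1}q^{(d-1)2^{d+2}}$. Since
$q\mid n$, we have $\lceil n\Delta\rceil-n\Delta\le\Delta$. Apply
Lemma~\ref{lift} with both boundaries equal to $\Delta$, and push
forward. This gives an $n$-complement $B^+$ with $S$ as an lc place.

If $q(K_X+B)$ is Cartier, then $n(B^+-B)$ is an effective Cartier
divisor. It passes through $x$, because $(X,B)$ is klt. Hence
$\lct(X,B;\mathfrak m_x)\ge1/n$.
\end{proof}

\section{Lower bounds and further questions}\label{examples}

\subsection{Sylvester-type examples}
The examples below are the usual Sylvester-sequence constructions,
started from $1/q$; compare \cite{Kol}. For $q\ge2$ put $s_0=q$ and
$s_{i+1}=s_i(s_i+1)$. Then
\begin{equation}\label{syl}
 s_k\ge q^{2^k},\qquad
 \frac1q=\sum_{i=0}^{k-1}\frac1{s_i+1}+\frac1{s_k}.
\end{equation}

\begin{example}\label{ex-global}
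Take general hyperplanes $H,H_0,\ldots,H_d$ in $\PP^d$, and put
\[
 B=\frac1qH+\sum_{i=0}^{d-1}\Bigl(1-\frac1{s_i+1}\Bigr)H_i
        +\Bigl(1-\frac1{s_d}\Bigr)H_d.
\]
This is a klt $q$-pair, and $\deg B=d+1$ by \eqref{syl}. Its only
complement is $B$ itself. Thus an $n$-complement exists only if
$s_d\mid n$, which forces $n\ge q^{2^d}$. This gives the necessary
exponent in Theorem~\ref{main} and Corollary~\ref{index}.
\end{example}

\begin{example}
Let $d\ge2$ and $s=s_{d-1}$. On $\mathbb A^d$ put
\[
 B=\frac1q\Div\Bigl(\sum_{i=0}^{d-2}x_i^{s_i+1}+x_{d-1}^{s-1}\Bigr).
\]
By \eqref{syl}, the reciprocals of the exponents sum to
$1/q+1/(s(s-1))$. So the pair is klt, and $q(K+B)$ is Cartier. Let $v$
be the monomial valuation with these reciprocals as weights. Its log
discrepancy is $1/(s(s-1))$, and $v(\mathfrak m_0)=1/(s-1)$. Hence
$\lct(\mathbb A^d,B;\mathfrak m_0)\le1/s\le q^{-2^{d-1}}$.
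\end{example}

\subsection{Further questions}
Is $2^d$ the optimal exponent in Theorem~\ref{main}? The reductions in
Section~\ref{nonexceptional} multiply $q$ only by constants, so this
is a question about exceptional pairs. Our factor $d$ enters in Steps
2 and 3 of Proposition~\ref{exc}, where one gap is used in all $d$
directions. In Example~\ref{ex-global} the denominators have very
different sizes.

A second question is whether every $\eps$-lc germ of dimension $d$
satisfies $\lct(X,B;\mathfrak m_x)\ge c\,\eps^{a}$, with $c$ and $a$
depending only on $d$. A klt germ with $q(K_X+B)$ Cartier is
$(1/q)$-lc, and Corollary~\ref{local} gives such a bound for these
germs with $\eps=1/q$. Our proof uses the bound on the index and does
not cover the general case.

\end{document}
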